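\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathsf Y}
\newcommand{\bu}{\mathbf u}
\newcommand{\ee}{\mathfrak e}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Multilinear restriction with curvature]{Multilinear Fourier restriction with curvature in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove multilinear restriction estimates with $L^2$ data for transversal smooth submanifolds of arbitrary dimensions. The exponent is given by a linear program in the second fundamental forms, and it is sharp for all quadratic models. As a consequence, the best exponent allowed by scaling is attained if and only if the second fundamental forms are jointly semistable on the common tangent space.
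\end{abstract}
\maketitle

\section{Introduction}

We first describe the estimates to be studied. Let $k\ge1$, let $S_1,\dots,S_k$ be smooth submanifolds of $\R^N$, and let $\zeta_j\in S_j$. Write $T_j$ and $N_j$ for the tangent and normal spaces of $S_j$ at $\zeta_j$. We always assume \emph{transversality}: the spaces $N_1,\dots,N_k$ are linearly independent. Put
\[
n_j=\dim N_j\ge1,\qquad n=\sum_j n_j,\qquad T=\bigcap_jT_j,\qquad m=\dim T=N-n,
\]
and suppose that $m\ge1$. Let $E_jf(z)=\int_{S_j}e^{2\pi iz\cdot\zeta}f(\zeta)\,d\sigma_j(\zeta)$. We say that $\mathcal R(p)$ holds if, for every $\epsilon>0$, there are neighborhoods of the points $\zeta_j$ such that
\begin{equation}\label{eq:R}
\Big\|\prod_{j=1}^k|E_jf_j|^{1/k}\Big\|_{L^p(B_R)}\lesssim_\epsilon R^\epsilon\prod_{j=1}^k\|f_j\|_2^{1/k}
\end{equation}
for all balls $B_R$ of radius $R\ge1$ and all $f_j$ supported in these neighborhoods. If $\mathcal R(p)$ holds at every $k$-tuple of points from given compact pieces of the $S_j$, then a finite covering gives \eqref{eq:R} on the whole pieces.

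Transversality alone gives $\mathcal R(2k/(k-1))$, see \cite{BCT,BBFL}. However curved the manifolds are, $\mathcal R(p)$ requires
\begin{equation}\label{eq:p0}
p\ge p_0:=\frac{2k(N+n)}{k(N+n)-2n}.
\end{equation}
In this article we determine exactly which curvature is needed for $\mathcal R(p_0)$.

\subsection{Previous results}
For a single hypersurface with nonvanishing Gaussian curvature, $\mathcal R(p_0)$ follows from the Stein--Tomas theorem \cite{Tom}. For two hypersurfaces, the range $p>p_0$ was obtained by Wolff \cite{Wol} for the cone and by Tao \cite{Tao03} for the paraboloid, and under more general hypotheses in \cite{Lee,Var,Bej1}. For $k$ hypersurfaces, $p_0=2(N+k)/(N+k-2)$ is the exponent of the $k$-linear restriction conjecture. Guth \cite{Gut18} proved a weaker, $k$-broad, estimate with this exponent. Bejenaru \cite{Bej2} treated $k=N-1$; see also the recent work \cite{BC}.

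In higher codimension it has been unclear what curvature should mean. This was stressed by Guo, Oh, Roos, Yung, and Zorin-Kranich \cite{GORYZ}, who classified decoupling inequalities for pairs of quadratic forms in three variables. For decoupling, all quadratic forms were later treated in \cite{GOZZ}. For linear $L^2$ restriction, Christ \cite{Chr} characterized the optimal estimate for quadratic manifolds of codimension two, and Mockenhaupt \cite{Moc} gave a sufficient condition in any codimension. Both conditions concern the determinant of the second fundamental form in a normal direction. Gressman \cite{Gre} defined well-curved submanifolds through geometric invariant theory, and Christ's condition was identified with this notion in \cite{DMV}. These and other conditions are compared in \cite{CLMP}. Bak, Lee, and Lee \cite{BLL} proved the optimal bilinear estimate assuming nondegeneracy in every normal direction, which is possible only in very small codimension.

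\subsection{The curvature exponent}
Let $Q_j:T\times T\to N_j$ be the restriction to $T$ of the second fundamental form of $S_j$ at $\zeta_j$. Take a basis $(v_i)$ of $T$ and bases $(y_{j,l})_l$ of the spaces $N_j$. Call weights $\alpha_i,\beta_{j,l}\ge0$ \emph{admissible} if
\begin{equation}\label{eq:adm}
y_{j,l}\cdot Q_j(v_i,v_{i'})\ne0\implies\beta_{j,l}\le\alpha_i+\alpha_{i'}.
\end{equation}
The \emph{curvature exponent} $c$ is the least constant such that
\begin{equation}\label{eq:c}
\sum_{j,l}\beta_{j,l}\le c\sum_i\alpha_i
\end{equation}
for all bases and all admissible weights. Only finitely many linear programs occur, so $c$ is rational or infinite. The weights $\alpha_i=1$, $\beta_{j,l}=2$ show that $c\ge2n/m$.

We call $(Q_1,\dots,Q_k)$ \emph{jointly semistable} if $c=2n/m$. By the real Hilbert--Mumford criterion \cite{Bir}, this is semistability under the group of $(g,h_1,\dots,h_k)\in SL(T)\times\prod_jGL(N_j)$ with $\prod_j\det h_j=1$. We will only use \eqref{eq:c}.

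There are linear coordinates $(\xi,\eta_1,\dots,\eta_k)\in\R^m\times\prod_j\R^{n_j}$ in which $T_j=\{\eta_j=0\}$. The \emph{quadratic models} are the manifolds $S_j=\{\eta_j=\frac12Q_j(\xi,\xi)\}$, with $\zeta_j=0$.

\subsection{The main inequality}

\begin{theorem}\label{thm:main}
If $c<\infty$, then $\mathcal R(p_c)$ holds, where
\[
p_c=\frac{2k(1+c)}{k(1+c)-c}.
\]
For the quadratic models, $\mathcal R(p)$ fails for every $p<p_c$.
\end{theorem}

\begin{theorem}\label{thm:char}
The estimate $\mathcal R(p)$ fails for every $p<p_0$. The estimate $\mathcal R(p_0)$ holds if and only if $(Q_1,\dots,Q_k)$ is jointly semistable.
\end{theorem}

The condition is a joint one: the manifolds can share the required curvature between them. This is already visible for hypersurfaces.

\begin{corollary}\label{cor:hyp}
Let $S_1,\dots,S_k$ be hypersurfaces.
\begin{enumerate}
\item If each $Q_j$ is nondegenerate on $T$, then $\mathcal R(p_0)$ holds.
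\item If each $Q_j$ is semidefinite, then $\mathcal R(p_0)$ holds if and only if
\[
\#\{j:Q_j|_{V\times V}=0\}\le\frac km\codim V\quad\text{for every subspace }V\subset T.
\]
\end{enumerate}
\end{corollary}

For example, if $k\ge m$, then one nonzero principal curvature per hypersurface can suffice. For $k=2$, Theorem~\ref{thm:char} characterizes the Wolff--Tao estimate in every codimension. It applies even if every form $y\cdot Q_j$ is degenerate, see Remark~\ref{rem:ex}. For $k=1$, the loss $R^\epsilon$ can be removed away from the endpoint.

\begin{corollary}\label{cor:lin}
Let $S$ be a compact piece of a smooth $m$-dimensional submanifold of $\R^{m+n}$. The extension operator maps $L^2(S)$ to $L^p(\R^{m+n})$ for every $p>2+4n/m$ if the second fundamental form is semistable at every point of $S$. If it is not semistable at some interior point, then this fails.
\end{corollary}

We do not obtain endpoint estimates without the loss $R^\epsilon$. Also, if $c>2n/m$ and the $S_j$ are not quadratic models, then terms outside the $Q_j$ may improve on $p_c$.

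\subsection{Novelty of the proof}
The proof in \cite{GORYZ} treats different variables at different scales, in an order found by hand. Here the order depends on the functions, and we use entropy to keep track of it.

Let $Z$ be a random point, distributed according to the integrand in \eqref{eq:R}. For each $j$ we attach to $Z$ a random frequency. The size of $E_jf_j(Z)$ is then controlled by the entropy $H(Z)$, the entropy $t_j$ of $Z$ along its wave packet, and a gain $\ee_j$ from the uncertainty principle.

If $t_j$ is large, then a wave packet usually contains a second point, displaced from $Z$ by some normal vector $y$. The linear map $y\cdot Q_j$ turns randomness of the frequency at one scale into randomness of the position at another. We sample such vectors at a bounded number of scales and condition on them. This costs a bounded amount of entropy, and it makes the problem linear. The outcome is a sequence of subspaces, indexed by scales, to which \eqref{eq:c} can be applied after a rearrangement.

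Several ingredients are borrowed. Passing from scale to scale by local orthogonality follows \cite{BCT,Gut15,BD}, and entropy along scales follows \cite{Hoc}. That a few bits cannot be correlated with most scales is the idea behind the entropy decrement argument in \cite{Tao16}. The extremal bodies in Section~\ref{sec:flags} play the role of the critical subspaces in \cite{BCCT}. The rearrangement is modeled on generic initial ideals \cite[Section 15.9]{Eis}. Notation and facts about entropy are collected in Appendix~\ref{app}.

\section{Sequences of subspaces}

In this section we extend \eqref{eq:c} from flags to sequences of subspaces that need not be nested.

\begin{proposition}\label{prop:alg}
Let $c<\infty$ and $L\ge1$. There is $\eta_0>0$ with the following property. Let $V_r,V_r'\subset T$ and $\Y_{j,r}\subset N_j$, $0\le r<L$, be subspaces. Suppose that $|y\cdot Q_j(v,v')|\le\eta_0$ for all unit vectors $y\in\Y_{j,r+r'}$, $v\in V_r$, $v'\in V'_{r'}$, whenever $r+r'<L$. Then
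\begin{equation}\label{eq:alg}
\sum_{j,r}\dim\Y_{j,r}\le\frac c2\sum_r(\codim V_r+\codim V_r').
\end{equation}
\end{proposition}

\begin{proof}
By compactness of Grassmannians, it suffices to consider $\eta_0=0$. Put $V_r=V_r'=T$ and $\Y_{j,r}=0$ for $r\ge L$.

Suppose first that $V_r,V'_r$ increase and $\Y_{j,r}$ decrease in $r$. Choose a basis $(v_i)$ adapted to both flags in $T$, and bases $(y_{j,l})$ adapted to the flags in $N_j$. Set
\[
\alpha_i=\min\{r:v_i\in V_r\},\quad\alpha_i'=\min\{r:v_i\in V'_r\},\quad\beta_{j,l}=\#\{r:y_{j,l}\in\Y_{j,r}\}.
\]
If $y_{j,l}\cdot Q_j(v_i,v_{i'})\neq0$, then $\beta_{j,l}\le\alpha_i+\alpha'_{i'}$. By symmetry of $Q_j$, also $\beta_{j,l}\le\alpha_{i'}+\alpha_i'$. Thus $(\alpha+\alpha')/2$ and $\beta$ are admissible, and \eqref{eq:c} gives \eqref{eq:alg}.

In general, take $D>NL$ and consider the spaces of vector-valued polynomials
\[
\mathcal V=\bigoplus_{r=0}^DV_r\,s^{D-r},\qquad\mathcal V'=\bigoplus_{r=0}^DV'_r\,s^{D-r},\qquad\mathcal W_j=\bigoplus_{r=0}^{2D}\Y_{j,r}^\perp\,s^{2D-r}.
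\]
The hypothesis says that $Q_j(\mathcal V,\mathcal V')\subset\mathcal W_j$. Substitute $s+\lambda$ for $s$ and let $\lambda\to\infty$. The limits exist, since the spaces trace out rational curves in Grassmannians. They have the same dimensions and satisfy the same inclusions.

The limits are invariant under translations of $s$. They are also invariant under dilations of $s$, because the original spaces are, and a dilation only rescales $\lambda$. So they are graded and closed under $d/ds$. They therefore have the displayed form, with $V_r,V'_r$ increasing and $\Y_{j,r}$ decreasing. By the choice of $D$, the new sequences have reached $T$ and $0$, respectively, at $r=D$. The first case now applies.
\end{proof}

\begin{remark}\label{rem:ex}
Take orthonormal bases. Suppose that, for each $j$, the matrices $y_{j,l}\cdot Q_j$ are orthonormal for the Hilbert--Schmidt product, and that $\sum_{j,l}(y_{j,l}\cdot Q_j)^2$ is a multiple of the identity. Then $c=2n/m$. Indeed, admissibility depends only on the flags determined by the weights, so it suffices to test orthonormal bases. Summing \eqref{eq:adm} against $|y_{j,l}\cdot Q_j(v_i,v_{i'})|^2$ then gives \eqref{eq:c}. An example is a multiple of the cross product, viewed as three quadratic forms on $\R^3\times\R^3$. All their linear combinations are degenerate.
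\end{remark}

\section{An uncertainty principle}

Let $\varrho(x)=(1+|x|)^{-3d}$ on $\R^d$. The following lemma selects a distribution of frequencies that accounts for the size of a function on a given distribution of positions.

\begin{lemma}\label{lem:UP}
Let $K\ge2$ be an integer, and let $\mu$ be a probability measure on $\Z^d\cap[0,K)^d$. Let $\Omega\subset K^{-1}\Z^d$ be finite and nonempty, and let $g_\omega\in L^2\setminus\{0\}$, $\omega\in\Omega$, have Fourier support in $\omega+[0,1/K]^d$. There are a probability measure $\nu$ on $\Omega$ and a number $\ee$ such that
\begin{multline}\label{eq:UP1}
\sum_x\mu(x)\log\int\Big|\sum_\omega g_\omega\Big|^2\varrho(\cdot-x)\\
\le\sum_\omega\nu(\omega)\log\int|g_\omega|^2\varrho(\cdot/K)+H(\nu)-H(\mu)-\ee+O(1).
\end{multline}
Moreover, for all bodies $\B\subset U_0\subset\dots\subset U_h\subset2K\B$ and all $J\subset\{1,\dots,h\}$,
\begin{equation}\label{eq:UP2}
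\ee\ge\sum_{i\in J}\Big(\log\frac{|U_i|}{|U_{i-1}|}-H(\mu;U_{i-1},U_i)-H(\nu;U_i^\circ,U_{i-1}^\circ)\Big)-O_h(1).
\end{equation}
In particular, $\ee\ge-O(1)$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of $\nu$.} For $r\in\R^\Omega$, put
\[
\Psi(r)=\sup\sum_x\mu(x)\log\int\Big|\sum_\omega F_\omega\Big|^2\big(\varrho(\cdot-x)+K^{-3d}\big).
\]
The supremum is over functions $F_\omega$ with Fourier support in $\omega+[-2/K,2/K]^d$ and $\|F_\omega\|_2^2\le e^{r_\omega}$. The logarithm of the norm of a holomorphic function with values in a Hilbert space is subharmonic. Applying the three lines theorem to $e^{z(r_\omega-r'_\omega)/2}F_\omega$, we see that $\Psi$ is convex. It is also increasing, and $\Psi(r+a\mathbf1)=\Psi(r)+a$. Hence its subgradients are probability measures.

Choose $\psi\approx\varrho^{1/2}$ with Fourier support in $\B$, by convolving $\varrho^{1/2}$ with a suitable nonnegative Schwartz function. Let $r^*_\omega=\log\|\psi(\cdot/K)g_\omega\|_2^2$, and let $\nu$ be a subgradient of $\Psi$ at $r^*$. Define $\ee$ by
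\[
H(\nu)-H(\mu)-\ee=\Psi(r^*)-\nu\cdot r^*=\min_r(\Psi(r)-\nu\cdot r).
\]
For $x\in[0,K)^d$ we have $\varrho(\cdot-x)\lesssim\varrho(\cdot/K)(\varrho(\cdot-x)+K^{-3d})$. This gives \eqref{eq:UP1}.

\emph{Step 2: weights.} Constants may now depend on $h$. Call a positive function $\Phi$ \emph{$U$-tempered} if $\Phi(x+x')\lesssim\Phi(x)(1+\|x'\|_U)^{C}$. For $i\in J$, consider all pairs of a $U_{i-1}$-tile $q$ and a $U_i$-tile $q'$ with $\mu(q\cap q')>0$. Pick $x_{q,q'}\in q\cap q'$, and set
\[
A_i(x)=\frac{|U_i|}{|U_{i-1}|}\sum_{q,q'}\mu(q\mid q')\,(1+\|x-x_{q,q'}\|_{U_{i-1}})^{-d-1}.
\]
The coefficients $\mu(q\mid q')$ of the points in any translate of $U_i$ have bounded sum. Hence $A_i$ has bounded averages over translates of $U_i$, and $A_i\lesssim|U_i|/|U_{i-1}|$. It is $U_{i-1}$-tempered, and
\begin{equation}\label{eq:Ai}
\sum_x\mu(x)\log A_i(x)\ge\log\frac{|U_i|}{|U_{i-1}|}-H(\mu;U_{i-1},U_i)-O(1).
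\end{equation}

Let $\mathcal P_i$ be the partition of $\Omega$ generated by the tilings for $U_0^\circ,\dots,U_i^\circ$. Let $\nu'$ be a strictly positive probability measure on $\Omega$. Let $\pi_i(\omega)$ be the $\nu'$-probability of the $\mathcal P_i$-class of $\omega$, given its $\mathcal P_{i-1}$-class. Put
\[
\Phi_i=\prod_{i'\in J,\ i'>i}A_{i'},\qquad\Pi_i=\prod_{i'\in J,\ i'\le i}\pi_{i'}.
\]
Then $\Phi_i$ is $U_i$-tempered. We claim that
\begin{equation}\label{eq:weighted}
\int\Big|\sum_\omega F_\omega\Big|^2\Phi_0\lesssim\sum_\omega\frac{\|F_\omega\|_2^2}{\Pi_h(\omega)}.
\end{equation}
Write $F_P=\sum_{\omega\in P}F_\omega$ and $\Sigma_i=\sum_{P\in\mathcal P_i}\Pi_i(P)^{-1}\int|F_P|^2\Phi_i$. The functions $F_P$, $P\in\mathcal P_i$, have Fourier supports in boundedly overlapping translates of $CU_i^\circ$. They are therefore almost orthogonal with respect to any $U_i$-tempered weight. To see this, compare the weight with its convolution with the square of a Schwartz function whose Fourier support lies in $U_i^\circ$, and use Plancherel's theorem. This shows that the left side of \eqref{eq:weighted} is $\lesssim\Sigma_0$, that $\Sigma_{i-1}\lesssim\Sigma_i$ for $i\notin J$, and that $\Sigma_h$ is bounded by a multiple of the right side.

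Let $i\in J$. By Cauchy--Schwarz, $|F_P|^2\le\sum_{P'}|F_{P'}|^2/\pi_i(P')$, where $P'\in\mathcal P_i$ runs over the classes in $P\in\mathcal P_{i-1}$. Next, $|F_{P'}|^2\lesssim|F_{P'}|^2*\chi$, where $\chi$ is an $L^1$-normalized rapidly decreasing function adapted to $U_i$. Finally, $(A_i\Phi_i)*\chi\lesssim\Phi_i$. So again $\Sigma_{i-1}\lesssim\Sigma_i$, and \eqref{eq:weighted} follows.

\emph{Step 3: proof of \eqref{eq:UP2}.} Take $e^{r_\omega}=\nu'(\omega)\Pi_h(\omega)$, and let $F=\sum F_\omega$ be as in the definition of $\Psi(r)$. Apply \eqref{eq:weighted} to the translates of $F$. Since $\|F\|_2\lesssim1$, and $\Phi_0\lesssim K^d$ is $\B$-tempered, we obtain
\[
\sum_{x\in\Z^d\cap[0,K)^d}\Phi_0(x)\int|F|^2\big(\varrho(\cdot-x)+K^{-3d}\big)\lesssim1.
\]
By \eqref{eq:Gibbs}, $\Psi(r)\le-H(\mu)-\sum_x\mu(x)\log\Phi_0(x)+O(1)$. As $\nu'\to\nu$,
\[
-\nu\cdot r\longrightarrow H(\nu)+\sum_{i\in J}H(\nu;U_i^\circ,U_{i-1}^\circ)+O(1).
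\]
Together with \eqref{eq:Ai}, this proves \eqref{eq:UP2}.
\end{proof}

\section{A random wave packet}\label{sec:chain}

Fix integers $\kappa,L\ge2$. Put $K=\kappa^L$, and let $M$ be a multiple of $L$. Let $\phi:[-1,2]^d\to\R^{d'}$ have bounded derivatives up to order $3d+3$. For $f$ supported in $[0,1)^d$ with $\|f\|_2=1$, write
\[
Ef(x,y)=\int f(\omega)e^{2\pi i(x\cdot\omega+y\cdot\phi(\omega))}\,d\omega.
\]
For $\omega\in\kappa^{-a}\Z^d$, let $f_{a,\omega}$ be the restriction of $f$ to $\omega+[0,\kappa^{-a})^d$. Let $Z=(\bar X,Y)$ be a random integer point of $[0,\kappa^M)^{d+d'}$ with $Ef(Z)\neq0$.

\subsection{Construction}
For $a=0,L,\dots,M$, we define a random \emph{cell} $C_a=(\Xi_a,y_a,x_a)$, with $\Xi_a\in\kappa^{-a}\Z^d$, $y_a=[Y]_{2a}$, and $x_a\in\kappa^a\Z^d$. Its mass is
\[
\mathfrak m(C_a)=\int|Ef_{a,\Xi_a}(x,y_a)|^2\varrho(\kappa^{-a}(x-x_a))\,dx.
\]
Start with $C_0=(0,Y,\bar X)$. Given $C_a$, put $B_a=(\Xi_a,y_a,[x_a]_{a+L})$. For each value of $B_a$, apply Lemma~\ref{lem:UP} to the nonzero functions among
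\[
x\mapsto Ef_{a+L,\omega}([x_a]_{a+L}+\kappa^ax,y_a),\qquad\omega\in\Xi_a+[0,\kappa^{-a})^d.
\]
Here $\mu$ is the conditional law of $\kappa^{-a}(x_a-[x_a]_{a+L})$ given $B_a$. We obtain a number $\ee(B_a)$ and a law $\nu$ for $\omega$. Draw $\Xi_{a+L}$ from $\nu$, using fresh randomness, and set
\[
x_{a+L}=\big[[x_a]_{a+L}+\nabla((y_a-y_{a+L})\cdot\phi)(\Xi_{a+L})\big]_{a+L}.
\]

Let $\Xi=\Xi_M$. For every integer $\sigma\ge0$, let $\Xi_\sigma$ be $\Xi$ rounded down to $\kappa^{-\sigma}\Z^d$. The \emph{position} of $Z$ at frequency resolution $\sigma$ is
\[
P_\sigma=\bar X+\nabla(Y\cdot\phi)(\Xi_\sigma).
\]
The following observation is used repeatedly. If $\sigma\le\sigma'$, then
\begin{equation}\label{eq:frame}
\Xi_{\sigma'}\text{ and }[Y]_b\text{ determine }P_{\sigma'}-P_\sigma\text{ up to }O(\kappa^b|\Xi_{\sigma'}-\Xi_\sigma|)=O(\kappa^{b-\sigma}).
\end{equation}
By induction on $a$, summing a geometric series of errors, we also have
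\begin{equation}\label{eq:xa}
x_a=P_a-\nabla(y_a\cdot\phi)(\Xi_a)+O(\kappa^a).
\end{equation}
With $a$ running over $0,L,\dots,M-L$, define
\[
s=\sum_aH(C_a\mid B_a),\qquad\ee=\sum_a\E\,\ee(B_a),\qquad t=H(Z\mid\Xi)-s.
\]

\subsection{Basic estimates}
Let $\ell(b)$ be the least multiple of $L$ that is at least $b/2$.

\begin{lemma}\label{lem:amp}
We have $\ee\ge-O(M)$ and
\begin{align}
\E\log|Ef(Z)|^2&\le-H(Z)+t-\ee+O(M),\label{eq:amp}\\
t&\le\sum_{b=1}^MH([Y]_{b-1}\mid C_{\ell(b)},[Y]_b)+O(M).\label{eq:time}
\end{align}
\end{lemma}

\begin{proof}
The function $Ef_{a+L,\omega}(\cdot,y_a)$ is the convolution of $Ef_{a+L,\omega}(\cdot,y_{a+L})$ with a kernel. Since $|y_a-y_{a+L}|\lesssim\kappa^{2(a+L)}$, integration by parts bounds this kernel by a multiple of
\[
\kappa^{-d(a+L)}\varrho\big(\kappa^{-a-L}(x+\nabla((y_a-y_{a+L})\cdot\phi)(\omega))\big).
\]
As $\varrho*\varrho\lesssim\varrho$, inequality \eqref{eq:UP1} gives
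\[
\E\log\mathfrak m(C_a)\le\E\log\mathfrak m(C_{a+L})+H(\Xi_{a+L}\mid Z,\Xi_a)-H(C_a\mid B_a)-\E\,\ee(B_a)+O(1).
\]
At the first scale, $|Ef(Z)|^2\lesssim\mathfrak m(C_0)$. At the last scale, \eqref{eq:Gibbs} gives
\[
\E\log\mathfrak m(C_M)\le\E\log\|f_{M,\Xi}\|_2^2\le-H(\Xi).
\]
Summing over $a$, and using $H(\Xi)-H(\Xi\mid Z)=H(Z)-H(Z\mid\Xi)$, we obtain \eqref{eq:amp}.

Next, $H(Z\mid\Xi)\le H(C_M\mid\Xi)+s+\sum_aH(B_a\mid C_{a+L})$, and the first term is $O(1)$. The pair $(C_{a+L},[Y]_{2a})$ leaves $O(1)$ possibilities for $B_a$. The chain rule now gives \eqref{eq:time}.
\end{proof}

We need a version of \eqref{eq:UP2} in which the bodies depend on a small amount of extra information.

\begin{lemma}\label{lem:cond}
Let $\U$ be a random variable on the same probability space. For each value $\bu$ of $\U$ and each $a$, choose a chain of at most $h$ bodies between $\kappa^a\B$ and $2\kappa^{a+L}\B$, and choose some of its steps $U\subset U'$. Then the expectation over $\bu$ of the sum of
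\[
\log\frac{|U'|}{|U|}-H(P_a;U,U'\mid\Xi_a,[Y]_{2a},\bu)-H(\Xi;U'^\circ,U^\circ\mid Z,\bu)
\]
over all $a$ and all chosen steps is at most $\ee+O_h(M)+o(M)$. The term $o(M)$ is uniform if $K$, $h$, and $H(\U)$ are bounded.
\end{lemma}

\begin{proof}
By the chain rule, $\sum_aI(\U;\Xi_{a+L}\mid Z,\Xi_a)\le H(\U)$. The variables $C_a$ and $\Xi$ are conditionally independent given $B_a$. Also, $C_a$ determines $B_a$, and $(B_a,\Xi)$ determines $C_{a+L}$. Hence
\[
I(\U;C_a\mid B_a)\le I(\U;C_a\mid B_a,\Xi)\le H(\U\mid C_{a+L},\Xi)-H(\U\mid C_a,\Xi),
\]
and these terms also have sum at most $H(\U)$.

By Pinsker's inequality, the law of $C_a$ given $(B_a,\U)$ differs from its law given $B_a$ by $o(1)$ in total variation, on average over $a$ and over the probability space. The same is true of the laws of $\Xi_{a+L}$ given $(Z,\Xi_a,\U)$ and given $B_a$. All these laws live on at most $K^d$ points. So the entropies of their images under any map differ by $o(1)$ on average, uniformly in the map. Now apply \eqref{eq:UP2} for each value of $(B_a,\U)$, take expectations, and use \eqref{eq:xa} and (E1).
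\end{proof}

\section{Proof of the main inequality}

\subsection{Reduction to an entropy inequality}
We first choose $L$ large, then $\kappa$ large depending on $L$, and finally let $M\to\infty$ through multiples of $L^2$. Put $K=\kappa^L$ and $\Delta=M/L$. An error term is \emph{negligible} if it is at most
\[
CL^{-1}M\log\kappa+C_LM+o(M).
\]
Here $C$ is independent of $L,\kappa,M$, the constant $C_L$ is independent of $\kappa,M$, and $o(M)$ is taken with $L,\kappa$ fixed. All bounds are uniform in the functions $f_j$. We write $\mathrm{Err}$ for such terms.

Translating $S_j$ does not change $|E_jf_j|$. So we may write $S_j$ as a graph $\eta_j=\phi_j(\omega)$ over $\omega=(\xi,(\eta_i)_{i\neq j})\in\R^{d_j}$, where $d_j=N-n_j$ and $\phi_j$ vanishes to second order at $0$. After a linear change of variables, we may assume that $u\cdot Q_j$ has operator norm at most $1$ whenever $|u|_\infty\le2$.

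Under the scaling $(\xi,\eta)\mapsto(\rho\xi,\rho^2\eta)$, with $\rho\to0$, the function $\phi_j$ converges smoothly to $\frac12Q_j(\xi,\xi)$. After scaling, shrinking the neighborhoods, and translating again, we may therefore assume that $f_j$ is supported in $[0,1/K)^{d_j}$, and that on this cube
\begin{equation}\label{eq:phi}
|\nabla\phi_j|\lesssim1/K,\qquad|\nabla^2\phi_j-Q_j\oplus0|\le1/K.
\end{equation}
The derivative bounds of Section~\ref{sec:chain} hold uniformly in $K$.

Let $p=p_c$ and $\|f_j\|_2=1$. Translations of $z$ correspond to modulations of the $f_j$. It therefore suffices to show that
\[
\Sigma:=\sum_{z\in\Z^N\cap[0,\kappa^M)^N}\prod_j|E_jf_j(z)|^{p/k}
\]
satisfies $\log\Sigma\le\mathrm{Err}$. Let $Z=(X,Y_1,\dots,Y_k)$ be distributed proportionally to the summand, so that
\[
\log\Sigma=H(Z)+\frac p{2k}\sum_j\E\log|E_jf_j(Z)|^2.
\]
For each $j$, run the construction of Section~\ref{sec:chain} with $Y=Y_j$ and $\bar X=(X,(Y_i)_{i\ne j})$. This gives numbers $s_j,t_j,\ee_j$. We omit the index $j$ from the random variables when it is fixed.

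\begin{proposition}\label{prop:ent}
With $\bar t=\sum_jt_j$ and $\bar\ee=\sum_j\ee_j$, we have
\[
\bar t\le c\,(H(Z)-\bar t+\bar\ee)+\mathrm{Err}.
\]
\end{proposition}

\begin{proof}[Proof of $\mathcal R(p_c)$ assuming Proposition~\ref{prop:ent}]
We have $\bar t\le\frac c{1+c}(H(Z)+\bar\ee)+\mathrm{Err}$. By \eqref{eq:amp},
\begin{align*}
\log\Sigma&\le H(Z)-\frac p{2k}\big(kH(Z)-\bar t+\bar\ee\big)+O(M)\\
&\le\Big(1-\frac p{2k}\Big(k-\frac c{1+c}\Big)\Big)H(Z)-\frac{p\,\bar\ee}{2k(1+c)}+\mathrm{Err}.
\end{align*}
The coefficient of $H(Z)$ vanishes, and $\bar\ee\ge-O(M)$.
\end{proof}

The rest of this section is the proof of Proposition~\ref{prop:ent}.

\subsection{Sampling normal vectors}
Let $b_0\in\{1,\dots,\Delta\}$ and $b_i=b_0+i\Delta$. We will average over $b_0$ at the end; the quantities in Proposition~\ref{prop:ent} do not depend on it.

Fix $j$ and $0\le i<L$, and put $b=b_i$. Draw $L$ conditionally independent copies $Z^1,\dots,Z^L$ of $Z$ given $(C_{\ell(b)},[Y]_b)$. Let $u_{j,i,l}$ be $\kappa^{-b}(Y^l-Y)$ rounded to $K^{-1}\Z^{n_j}$. Let $\U$ be the collection of all vectors $u_{j,i,l}$. Then
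\begin{equation}\label{eq:HU}
H(\U)=O_{L,\kappa}(1).
\end{equation}

Run through $l=1,\dots,L$, and keep $u_{j,i,l}$ if its distance from the span of the vectors already kept exceeds $1/\kappa$. Let $\Y_{j,i}$ be the span of the vectors kept. Every unit vector in $\Y_{j,i}$ is a linear combination of them with coefficients $O(\kappa^n)$.

\begin{lemma}\label{lem:rank}
On average over $b_0$, we have $\bar t\le\Delta\log\kappa\sum_{j,i}\E\dim\Y_{j,i}+\mathrm{Err}$.
\end{lemma}

\begin{proof}
Fix $j,i$. At most $n$ vectors are kept, so some index $l$ is kept with probability at most $n/L$. Condition on $C_{\ell(b)}$, $[Y]_b$, $Z$, and the earlier copies. If $l$ is not kept, then $[Y^l]_{b-1}$ has $O(\kappa^r)$ possible values, where $r\le\dim\Y_{j,i}$ is the dimension of the current span. Hence
\[
H([Y]_{b-1}\mid C_{\ell(b)},[Y]_b)\le(\E\dim\Y_{j,i}+n^2/L)\log\kappa+O(1).
\]
As $b_0$ and $i$ vary, $b_i$ takes each value in $\{1,\dots,M\}$ once. Apply \eqref{eq:time}.
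\end{proof}

\subsection{Comparing the entropies of positions}
Cut $[0,M)$ at the points of $L\Z\cup(b_0+L\Z)$. The resulting intervals $w=[a,a')$ are called \emph{windows}. They have length at most $L$, and each reflection $x\mapsto b_i-x$ preserves the set of cuts. Let $a_0$ be the largest multiple of $L$ with $a_0\le a$. Call $w$ \emph{regular} if $a\ge10L$ and $|2a-b_i|>10L$ for all $i\ge0$. Only $O(L)$ windows are not regular, so their total contribution below is $o(M)$.

Fix a value $\bu$ of $\U$, an index $j$, and a window $w$. For bodies $\kappa^a\B\subset U\subset U'\subset2\kappa^{a'}\B$ in $\R^{d_j}$, put
\[
G_{\sigma,b}(U,U')=H(P_\sigma;U,U'\mid\Xi_\sigma,[Y]_b,\bu).
\]
For functions of this kind, write $|G|=G(\kappa^a\B,2\kappa^{a'}\B)$, and write $G\preceq G'$ if $G\le G'+O(1)$ on all pairs. These functions are additive along chains of bodies. Consequently:
\begin{equation}\label{eq:chain}
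\parbox{0.82\textwidth}{If $G\preceq G'$, then the sum of $G'-G$ over any set of steps of a chain with $h$ steps is at most $|G'|-|G|+O(h)$.}
\end{equation}
By (E2) and \eqref{eq:frame}, and since $|\Xi|\lesssim\kappa^{-L}$, for $\sigma\le\sigma'$ and $b\le b'$ we have
\begin{equation}\label{eq:mono}
G_{\sigma,b}\preceq G_{\sigma,b'},\qquad G_{\sigma',b}\preceq G_{\sigma,b}\quad\text{if }b\le a+\max(\sigma,L).
\end{equation}

For regular $w$, list the following pairs in order:
\[
(0,a');\qquad(b_i-a,b_i)\ \text{ for those $i$ with }a'\le b_i\le2a_0;\qquad(a_0,2a_0).
\]
Call them $(\sigma^r,b^r)$, $r=0,\dots,r_*$. Both coordinates are nondecreasing in $r$. Put $G^r=G_{\sigma^r,b^r}$ and $G^{r,-}=G_{\sigma^{r+1},b^r}$. By \eqref{eq:mono}, $G^{r,-}\preceq G^r$ and $G^{r,-}\preceq G^{r+1}$. Define
\[
\Gamma_{j,w}=\sum_{r<r_*}(G^{r+1}-G^{r,-}).
\]
Then, for every $r$,
\begin{equation}\label{eq:Gamma}
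G^r\le G^0+\Gamma_{j,w}+O_L(1).
\end{equation}

The point is that $G^0$ is essentially the same for all $j$. For a body $U\subset\R^m$, write $\widetilde U=U\times\kappa^{a'}\B\subset\R^{d_j}$, and put $G^*_w(U,U')=H(X;U,U'\mid[Z]_{a'},\bu)$. By \eqref{eq:phi},
\begin{equation}\label{eq:common}
G^0(\widetilde U,\widetilde{U'})=G_w^*(U,U')+O(1).
\end{equation}

\begin{lemma}\label{lem:gain}
We have $\E\sum_w\big(|G^*_w|+\sum_j|\Gamma_{j,w}|\big)\le H(Z)-\bar t+\mathrm{Err}$, where $w$ runs over the regular windows.
\end{lemma}

\begin{proof}
Let $\tilde t_j=\sum_wH([Y]_a\mid[\bar X]_a,[Z]_{a'},\U)$, summed over all windows. The chain rule gives
\[
\E\sum_w|G^*_w|+\sum_j\tilde t_j\le H(Z)+O(M).
\]
So it suffices to prove, for fixed $j$, that $\E\sum_w|\Gamma_{j,w}|\le\tilde t_j-t_j+\mathrm{Err}$. We have
\[
|\Gamma_{j,w}|=|G^{r_*}|-|G^0|+\sum_{r<r_*}(|G^r|-|G^{r,-}|).
\]
By \eqref{eq:xa}, $\E\sum_w|G^{r_*}|\le s_j+O(M)$. By the chain rule and \eqref{eq:HU}, $\E\sum_w|G^0|\ge H(Z)-\tilde t_j-\mathrm{Err}$. Since $t_j=H(Z)-I(\Xi;Z)-s_j$, it remains to show that
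\begin{equation}\label{eq:loss}
\E\sum_w\sum_{r<r_*}(|G^r|-|G^{r,-}|)\le I(\Xi;Z)+\mathrm{Err}.
\end{equation}

We have $\sigma^1\le2\Delta$. So the expectation of the term $r=0$ is at most $I([Z]_a;\Xi_{2\Delta}\mid[Z]_{a'},\U)+O(1)$. The sum over $w$ is at most $H(\Xi_{2\Delta})+O(M)$, which is negligible.

If $b^r=b_i$ with $0<r<r_*$, then $\sigma^{r+1}\le b_{i+1}-a$; for the last such $r$ this uses regularity. Thus the corresponding term is at most $\Lambda_{w,i}+O(1)$, where
\[
\Lambda_{w,i}=|G_{(b_i-a)_+,b_i}|-|G_{(b_{i+1}-a)_+,b_i}|.
\]
We define $\Lambda_{w,i}$ in this way for all windows and all $0\le i\le2L$. By \eqref{eq:mono}, it is at least $-O(1)$.

Fix $i$ and $b\in\{b_i,b_{i+1}\}$, and condition on $[Y]_{b_i}$ and $\U$. Run through the windows from top to bottom. At $[a,a')$, reveal first $\Xi_{(b-a)_+}$ and then the position at resolution $\kappa^a$. At the end, reveal the rest of $\Xi$. By \eqref{eq:frame}, each change of frequency resolution alters the information about the position by $O(1)$. The chain rule gives
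\begin{multline*}
\E\sum_w|G_{(b-a)_+,b_i}|+\sum_{[\sigma,\sigma')}H(\Xi_{\sigma'}\mid\Xi_\sigma,[Y]_{b_i},[P_\sigma]_{b-\sigma},\U)\\
=H(\Xi,[P_M]_0\mid[Y]_{b_i},\U)+O(M),
\end{multline*}
where both sums run over all windows. Subtract these identities for the two values of $b$. With
\[
\mathcal K(b)=\sum_{[\sigma,\sigma')}H(\Xi_{\sigma'}\mid\Xi_\sigma,[Y]_b,[P_\sigma]_{b-\sigma},\U),
\]
we get $\E\sum_w\Lambda_{w,i}\le\mathcal K(b_{i+1})-\mathcal K(b_i)+O(M)$. This telescopes in $i$. Since $H(\Xi\mid Z,\U)\le\mathcal K(b)\le H(\Xi)$, we obtain \eqref{eq:loss} from \eqref{eq:HU}.
\end{proof}

\subsection{From frequency to position}
For a window $w=[a,a')$ and a body $\kappa^{-a'}\B\subset V\subset\kappa^{-a}\B$ in $\R^m$, put
\[
F_{j,w}(V)=H([\Xi]_{V\times\kappa^{-a'}\B}\mid Z,\bu).
\]
This is where curvature enters.

\begin{lemma}\label{lem:shear}
Let $w$ be regular, let $i<L$ satisfy $a'\le b_i\le2a_0$, and fix $j,l$. Put $b=b_i$, $w'=[\sigma,\sigma')=[b-a',b-a)$, and $A=\kappa^b\,u_{j,i,l}\cdot Q_j$. There are additive functions $D^-\preceq D$ with $D^-\preceq G_{\sigma',b}$ such that
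\begin{equation}\label{eq:shear}
D(\widetilde U,\widetilde{U\vee AV})\ge F_{j,w'}(V\cap A^{-1}U)-F_{j,w'}(V)-O(1)
\end{equation}
whenever $\kappa^a\B\subset U\subset\kappa^{a'}\B$ and $\kappa^{-\sigma'}\B\subset V\subset\kappa^{-\sigma}\B$. On average over $b_0$, the expectation of the sum of $|D|-|D^-|$ over all $w,i,j,l$ is negligible.
\end{lemma}

\begin{proof}
Write $Z^l=(\bar X',Y')$ and $P'_\sigma=\bar X'+\nabla(Y'\cdot\phi)(\Xi_\sigma)$. By regularity, $\sigma'\le\ell(b)\le a$. The points $Z$ and $Z^l$ share the cell $C_{\ell(b)}$, so \eqref{eq:xa} gives $P'_{\ell(b)}=P_{\ell(b)}+O(\kappa^a)$. Let $\xi$ and $\xi_\sigma$ be the $\R^m$-components of $\Xi$ and $\Xi_\sigma$. Since $Y'-Y=\kappa^bu_{j,i,l}+O(\kappa^{b-L})$, it follows from \eqref{eq:phi} that
\begin{equation}\label{eq:copy}
P'_{\sigma'}=P_{\sigma'}+O(\kappa^a),\qquad P'_\sigma=P_\sigma-(A(\xi-\xi_\sigma),0)+O(\kappa^a).
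\end{equation}

Let $D(U,U')=H(P'_\sigma;U,U'\mid\Xi_\sigma,[Y']_{b-L},\bu)$. Define $D^-$ in the same way, conditioning also on $\Xi_{\sigma'}$. Then $D^-\preceq D$. The relation $D^-\preceq G_{\sigma',b}$ follows from \eqref{eq:frame}, the first part of \eqref{eq:copy}, and $[Y']_b=[Y]_b$.

To prove \eqref{eq:shear}, condition further on $Z$ and on the components of $\Xi_{\sigma'}$ outside $\R^m$. Given $Z$ and $\bu$, there are $O(1)$ possibilities for $[Y']_{b-L}$. By the second part of \eqref{eq:copy}, $P'_\sigma$ can then be replaced by $-(A\xi,0)$. Now (E3) gives \eqref{eq:shear}.

For the last assertion, let
\[
\mathcal K_{w'}(b)=H(\Xi_{\sigma'}\mid\Xi_\sigma,[Y]_b,[P_\sigma]_{b-\sigma}),\qquad\mathcal T_\sigma=(\Xi_\sigma,[Y']_{b-L},[P'_\sigma]_{b-L-\sigma}).
\]
The pairs $(Z^l,\Xi_{\sigma'})$ and $(Z,\Xi_{\sigma'})$ have the same law. By the symmetry of mutual information, up to errors $O(1)$,
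\begin{align*}
\E(|D|-|D^-|)&=I([P'_\sigma]_a;\Xi_{\sigma'}\mid\Xi_\sigma,[Y']_{b-L},[P'_\sigma]_{a'},\U)\\
&\le\mathcal K_{w'}(b)-H(\Xi_{\sigma'}\mid\mathcal T_\sigma,\U)\\
&=\mathcal K_{w'}(b)-\mathcal K_{w'}(b-L)+I(\Xi_{\sigma'};\U\mid\mathcal T_\sigma).
\end{align*}
By \eqref{eq:frame}, $\mathcal T_{\sigma'}$ leaves $O(1)$ possibilities for $(\mathcal T_\sigma,\Xi_{\sigma'})$. So the last term has sum at most $H(\U)+O(M)$ over $w'$.

The differences $\mathcal K_{w'}(b)-\mathcal K_{w'}(b-L)$ are at least $-O(1)$, so we may sum them over all $w'$ and all $i<L$. Let $b_0$ run through a residue class modulo $L$. The windows do not change, and $b_i$ runs through this class in $\{1,\dots,M\}$. The sum telescopes to at most $d_jM\log\kappa$. There are $\Delta/L$ such values of $b_0$, so the average is $O_{L,\kappa}(1)$.
\end{proof}

\subsection{A chain of bodies in each window}\label{sec:flags}
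Let $\Theta=\{1/L,\dots,(L-1)/L\}$. For each $j$, each window $w$, and each $\theta\in\Theta$, choose a body $V_{j,w,\theta}$ between $\kappa^{-a'}\B$ and $\kappa^{-a}\B$ that minimizes
\[
F_{j,w}(V)+\theta\log|V|
\]
up to an error of $1$. All these choices depend on $\bu$.

For regular $w$, we build an increasing chain of bodies in $\R^m$, starting from $\kappa^a\B$. Run through $\theta\in\Theta$ in decreasing order. For each $\theta$, perform the following steps $U\to U'$, in any order:
\begin{enumerate}
\item[(I)] for each $j$, take $U'=U\vee V^\circ$ with $V=V_{j,w,1-\theta}$;
\item[(II)] for each $i,j,l$ as in Lemma~\ref{lem:shear}, take $U'=U\vee AV$ with $V=V_{j,w',\theta}$.
\end{enumerate}
All the bodies lie in $\kappa^{a'}\B$. Let $U_{w,\theta}$ be the body reached after the steps for $\theta$. For the other windows, put $U_{w,\theta}=\kappa^{a'}\B$. Write
\[
\mathfrak v(w,\theta)=\log(|U_{w,\theta}|/|\kappa^a\B|).
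\]

\begin{lemma}\label{lem:vol}
On average over $b_0$,
\[
\E\,\frac1L\sum_{\theta\in\Theta}\sum_w\mathfrak v(w,\theta)\le H(Z)-\bar t+\bar\ee+\mathrm{Err}.
\]
\end{lemma}

\begin{proof}
Consider a step $U\to U'$ with parameter $\theta$ in a regular window. Put $\delta=\log(|U'|/|U|)$. Below, the functions $G^r,\Gamma_{j,w},D,D^-$ are evaluated at $(\widetilde U,\widetilde{U'})$, and $G^*_w$ is evaluated at $(U,U')$.

For a step of type (II), the minimality of $V$, together with (E3) and \eqref{eq:shear}, gives $\theta\delta\le D+O(1)$. The function $G_{\sigma',b}$ is one of the $G^r$. So \eqref{eq:Gamma} and \eqref{eq:common} give
\begin{equation}\label{eq:II}
\theta\delta\le G^*_w+\Gamma_{j,w}+(D-D^-)+O_L(1).
\end{equation}

For a step of type (I), we have $U'^\circ=U^\circ\cap V$. By (E3) with the identity map, and by the minimality of $V$,
\begin{align*}
F_{j,w}(U'^\circ)-F_{j,w}(U^\circ)&\le F_{j,w}(V)-F_{j,w}(V\vee U^\circ)+O(1)\\
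&\le(1-\theta)\delta+O(1).
\end{align*}
Let $\mathcal E=\delta-G^{r_*}-F_{j,w}(U'^\circ)+F_{j,w}(U^\circ)$. Then $\theta\delta\le G^{r_*}+\mathcal E+O(1)$, and hence
\begin{equation}\label{eq:I}
\theta\delta\le G^*_w+\Gamma_{j,w}+\mathcal E+O_L(1).
\end{equation}

Sum \eqref{eq:II} and \eqref{eq:I} over the $O_L(1)$ steps in each window, and then over the windows. By summation by parts, the left sides add up to $L^{-1}\sum_{\theta,w}\mathfrak v(w,\theta)$, apart from the windows that are not regular. On the right we use \eqref{eq:chain}. Lemma~\ref{lem:gain} bounds the contribution of $G^*_w$ and $\Gamma_{j,w}$. Lemma~\ref{lem:shear} bounds that of $D-D^-$.

Finally, fix $j$. For the at most two windows in $[a_0,a_0+L)$, the bodies $\widetilde U$ form a single chain. Up to $O(1)$, the quantity $\mathcal E$ is the summand in Lemma~\ref{lem:cond}. So the terms $\mathcal E$ with index $j$ contribute at most $\ee_j+\mathrm{Err}$.
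\end{proof}

\subsection{Conclusion}
Fix $b_0$, $\bu$, and $\theta$. For $w=[a,a')$, put $\mathcal N_{w,\theta}=\kappa^aU_{w,\theta}^\circ\subset\B$. Suppose that windows $w$ and $w'$, of length $\lambda$, are reflections of each other under $x\mapsto b_i-x$, where $i<L$. We claim that
\begin{equation}\label{eq:null}
|u_{j,i,l}\cdot Q_j(v,v')|\le\kappa^{-\lambda}\qquad\text{for all }j,l,\ v\in\mathcal N_{w,\theta},\ v'\in\mathcal N_{w',1-\theta}.
\end{equation}
The claim is symmetric under $(w,\theta)\leftrightarrow(w',1-\theta)$, so we may assume that $w$ is the higher window. If $w$ is not regular, then $\mathcal N_{w,\theta}=\kappa^{-\lambda}\B$, and the claim is trivial. If $w$ is regular, then $a'\le b_i\le2a_0$. Step (II) gives $AV_{j,w',\theta}\subset U_{w,\theta}$. We also have $U^\circ_{w',1-\theta}\subset V_{j,w',\theta}$, by step (I) if $w'$ is regular and trivially otherwise. These two inclusions give \eqref{eq:null}.

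Let $V_{w,\theta}^\rho$ be the span of those semiaxes of the John ellipsoid inscribed in $\mathcal N_{w,\theta}$ that have length at least $\kappa^{-\rho}$. Then
\begin{equation}\label{eq:layer}
\log\kappa\int_0^\infty\codim V^\rho_{w,\theta}\,d\rho=\mathfrak v(w,\theta)+O(1).
\end{equation}
If $\rho,\rho'\ge0$ and $\rho+\rho'=\lambda-n-1$, then \eqref{eq:null} gives
\[
|y\cdot Q_j(v,v')|\lesssim1/\kappa
\]
for unit vectors $y\in\Y_{j,i}$, $v\in V^\rho_{w,\theta}$, and $v'\in V^{\rho'}_{w',1-\theta}$. For large $\kappa$, this is below the constant $\eta_0$ of Proposition~\ref{prop:alg}.

Let $w_0\subset[0,\Delta)$ be a window of length $\lambda$. Let $w_0'\subset[0,\Delta)$ be the window congruent to $b_0-w_0$ modulo $\Delta$. For $0\le r<L$, put $w_r=w_0+r\Delta$ and $w'_r=w'_0+r\Delta$. There is $\iota\in\{0,1\}$ such that $w_r$ and $w'_{r'}$ are reflections of each other under $x\mapsto b_{r+r'+\iota}-x$.

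Apply Proposition~\ref{prop:alg} to $V^\rho_{w_r,\theta}$, $V^{\rho'}_{w'_r,1-\theta}$, and $\Y_{j,r+\iota}$, where $\Y_{j,L}:=0$. Integrate over $\rho\in[0,\lambda-n-1]$ and use \eqref{eq:layer}. With $\mathsf y=\sum_{j,i}\dim\Y_{j,i}\le nL$, we obtain
\[
\lambda\,\mathsf y\log\kappa\le\frac c2\sum_r\big(\mathfrak v(w_r,\theta)+\mathfrak v(w'_r,1-\theta)\big)+O(L\log\kappa)+O_L(1).
\]
This is trivially true also if $\lambda\le n+1$. Sum over the at most $2\Delta/L$ windows $w_0$, and average over $\theta\in\Theta$. This gives
\[
\Delta\,\mathsf y\log\kappa\le\frac cL\sum_{\theta\in\Theta}\sum_w\mathfrak v(w,\theta)+\mathrm{Err}.
\]
Take expectations and average over $b_0$. Lemmas~\ref{lem:rank} and~\ref{lem:vol} now prove Proposition~\ref{prop:ent}. \qed

\section{Lower bounds and consequences}

We use Knapp examples. Take admissible weights, and take coordinates $\xi_i,\eta_{j,l}$ corresponding to the chosen bases. Put $\alpha=\sum\alpha_i$ and $\beta=\sum\beta_{j,l}$, and consider the box
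\[
\Pi=\{|\xi_i|\le\delta^{\alpha_i},\ |\eta_{j,l}|\le\delta^{\beta_{j,l}}\}.
\]
Let $f_j$ be the indicator of the projection of $c_0\Pi$ to $T_j$, where $c_0>0$ is small and independent of $\delta$.

For the quadratic models, \eqref{eq:adm} shows that the graph over the support of $f_j$ lies in $O(1)\Pi$. The same is true for general $S_j$ if all $\alpha_i$ are close to $1$ and all $\beta_{j,l}$ are close to $2$. Indeed, the remaining terms of $\phi_j$ are $O(|\xi|^3+|\xi||\eta|+|\eta|^2)$.

In both cases, $|E_jf_j|\gtrsim\|f_j\|_2^2\approx\delta^{\alpha+\beta-\sum_l\beta_{j,l}}$ on a small multiple of $\Pi^\circ$. This set has volume $\approx\delta^{-\alpha-\beta}$ and diameter $\delta^{-O(1)}$. Letting $\delta\to0$, we see that $\mathcal R(p)$ implies
\begin{equation}\label{eq:knapp}
p\ge\frac{2k}{k-\beta/(\alpha+\beta)}.
\end{equation}
This completes the proof of Theorem~\ref{thm:main}.

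\begin{proof}[Proof of Theorem~\ref{thm:char}]
The weights $\alpha_i=1$, $\beta_{j,l}=2$ in \eqref{eq:knapp} give $p\ge p_0$. If $c=2n/m$, then $p_c=p_0$, and Theorem~\ref{thm:main} applies. Otherwise there are admissible weights with $\beta>(2n/m)\alpha$. For small $\epsilon>0$, the weights $1+\epsilon\alpha_i$ and $2+\epsilon\beta_{j,l}$ are admissible and satisfy the same strict inequality. Then \eqref{eq:knapp} shows that $\mathcal R(p)$ fails for all $p$ up to some exponent larger than $p_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
If $Q_j$ is nondegenerate, then $Q_j(v_i,v_{\pi(i)})\neq0$ for some permutation $\pi$ and all $i$. Hence $\beta_j\le2\alpha/m$, which proves (1).

For (2), let $V_s=\operatorname{span}\{v_i:\alpha_i\le s\}$. The form $Q_j$ vanishes on $V_s\times V_s$ for $s<\beta_j/2$. So the stated condition gives
\[
\beta\le\frac{2k}m\int_0^\infty\codim V_s\,ds=\frac{2k}m\,\alpha.
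\]
Conversely, let $V$ violate the condition. Give weight $0$ to a basis of $V$ and weight $1$ to a complementary basis. Put $\beta_j=2$ if $Q_j$ vanishes on $V\times V$, and $\beta_j=0$ otherwise. These weights are admissible by semidefiniteness, and they show that $c>2k/m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
Here $p_0=2+4n/m$. Necessity was shown in the proof of Theorem~\ref{thm:char}. For sufficiency we follow Tomas. Fix $p>p_0$ and a small $\epsilon>0$. By compactness, it suffices to consider a smooth positive measure $\mu$ on a small piece of the manifold on which \eqref{eq:R} holds with exponent $p_0$. Since $c<\infty$, no form $y\cdot Q$ with $y\neq0$ vanishes. So $|\widehat\mu(z)|\lesssim|z|^{-1/2}$, by van der Corput's lemma.

Split $\widehat\mu=\sum_{r\ge0}\mathcal K_r$ smoothly into pieces supported where $1+|z|\approx2^r$. Convolution with $\mathcal K_r$ has $L^1\to L^\infty$ norm $O(2^{-r/2})$. Its multiplier is a superposition of translates of $\mu$, with bounded total weight. Localizing to balls of radius $2^r$, and applying \eqref{eq:R} and its dual, we see that the $L^{p_0'}\to L^{p_0}$ norm is $O(2^{2\epsilon r})$. By interpolation, the $L^{p'}\to L^p$ norms are summable if $\epsilon$ is small. The $TT^*$ argument finishes the proof.
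\end{proof}

\appendix
\section{Facts about entropy}\label{app}

\subsection{Notation}
All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information. Conditioning on $\bu$ means working under the law conditioned on the event $\U=\bu$.

A \emph{body} is an origin-symmetric convex body, and $\B$ is the Euclidean unit ball. We write $U^\circ$ for the polar body and $U\vee U'$ for the convex hull of the union. By John's theorem, $|U||U^\circ|\approx1$, and there is a parallelepiped comparable to $U$. Fix a tiling by its translates, and let $[v]_U$ be the tile containing $v$. For an integer $b\ge0$, let $[v]_b$ be $v$ rounded down to $\kappa^b\Z^d$. For $b<0$, put $[v]_b=[v]_0$. For $U\subset U'$, set
\[
H(v;U,U'\mid\A)=H([v]_U\mid\A)-H([v]_{U'}\mid\A).
\]
If a probability measure appears in place of $v$, we mean a random vector with this law.

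\subsection{Inequalities}
Any translate of $CU$ meets $O(1)$ tiles for $U$. Hence $H(v;U,U'\mid\A)=H([v]_U\mid[v]_{U'},\A)+O(1)$. This gives the first two of the following facts.
\begin{enumerate}
\item[(E1)] The quantity $H(v;U,U'\mid\A)$ changes by $O(1)$ if we add to $v$ a function of $\A$ and an error in $CU$, or if we replace the bodies by comparable ones. The same is true if we condition on a further variable for which $\A$ and $[v]_{U'}$ leave $O(1)$ possibilities.
\item[(E2)] We have $-O(1)\le H(v;U,U'\mid\A,\A')\le H(v;U,U'\mid\A)+O(1)$.
\item[(E3)] For a linear map $A$ and bodies $U,V$,
\begin{align*}
H(Av;U,U\vee AV\mid\A)&\ge H(v;V\cap A^{-1}U,V\mid\A)-O(1),\\
|U\vee AV|/|U|&\approx|V|/|V\cap A^{-1}U|.
\end{align*}
\end{enumerate}
For the first part of (E3), condition on $[v]_V$. This leaves $O(1)$ possibilities for $[Av]_{U\vee AV}$. The variables $[Av]_U$ and $[v]_{V\cap A^{-1}U}$ then determine each other up to $O(1)$ possibilities. For the second part, both quotients are comparable to the number of translates of $U$ needed to cover $AV$.

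Finally, for a probability measure $\mu$ and a nonnegative function $g$, Jensen's inequality gives
\begin{equation}\label{eq:Gibbs}
\sum_x\mu(x)\log g(x)+H(\mu)\le\log\sum_xg(x).
\end{equation}

\end{document}
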